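\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\G{{\mathbb G}}
\def\P{{\mathbb P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\depth}{depth}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title[Manifolds with Linear Syzygies]{On the structure of projective manifolds satisfying property $N_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\P^r$ be a smooth complex projective variety of dimension $n$ and codimension $e$ satisfying Green--Lazarsfeld's property $N_2$. We prove that if $n\geq 100\sqrt e$, then $X$ is fibred in linear spaces or quadrics over a base of dimension at most $Ce/n$, where $C$ is an absolute constant. Both orders of magnitude are optimal, as Grassmannians of lines and Segre varieties show. In particular, if $X$ has Picard number one and is not a quadric, then its codimension is at least quadratic in its dimension. If instead the codimension is at most a fixed multiple of the dimension, then the base has bounded dimension. We apply the result to secant loci and simple linear projections.
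\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X\subset\P^r$ be a nondegenerate smooth irreducible complex projective variety of dimension $n$ and codimension $e\geq1$. When $X$ satisfies property $N_2$, E. Park \cite{P} showed that the secant locus $\Sigma_q(X)$ of a point $q\notin X$ is empty or a quadric, and that it governs the projection of $X$ from $q$. It is then natural to ask which varieties have this property. The standard examples of large dimension are of two kinds. Some, like quadrics, rational normal scrolls and Segre varieties, are fibred in linear spaces or quadrics. Others, like Grassmannians and Veronese varieties, have codimension at least of order $n^2$. This suggests the following problem.

\begin{enumerate}
\item[$(\star)$] Determine how small the codimension of an $n$-dimensional manifold satisfying property $N_2$ can be, and describe the structure that small codimension forces on it.
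\end{enumerate}

The restrictions that we know from the literature are linear in $n$. Ionescu and Russo \cite{IR} proved Hartshorne's conjecture for manifolds cut out by quadrics. It follows that $n\leq 2e$ if $X$ satisfies $N_2$ and is not a quadric. Russo's divisibility theorem \cite{R} bounds the secant defect of such an $X$ by $O(\log n)$, which gives $e\geq n-O(\log n)$. Neither result restricts $X$ once $e\geq n$.

{\bf Theorem \ref{thm:main}} answers $(\star)$ up to absolute constants. It says that if $n\geq100\sqrt e$, then there is a Mori contraction $\phi:X\to B$ whose general fibre is a linear space or a smooth quadric, and that
\begin{equation*}
n\cdot\dim B\ \leq\ C\,e .
\end{equation*}
For $n<100\sqrt e$ the same inequality holds with $B=X$. So every manifold satisfying $N_2$ is fibred in linear spaces (possibly points) or quadrics, and its codimension is, up to a constant factor, at least that of a Segre variety with base and fibre of the same dimensions. Two special cases, stated in {\bf Corollary \ref{cor:main}}, are the following.
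\begin{enumerate}
\item[(a)] If $X$ has Picard number one and is not a quadric, then $e>n^2/10^4$. Grassmannians of lines have $e=n(n-2)/8$.
\item[(b)] If $e\leq Mn$ and $n\geq10^4M$, then $X$ is fibred in linear spaces or quadrics over a base of dimension at most $CM$.
\end{enumerate}
We use only Vermeire's condition $K_2$, which asks that the Koszul relations among the quadrics be generated by linear syzygies. Projective normality plays no role.

The proof compares lower and upper bounds for the number of quadrics which $X$ induces on a linear subspace. The lower bound, {\bf Proposition \ref{prop:section}}, is quadratic in the codimension of the linear section; see \cite{AS,HK} for earlier lower bounds on the number of quadrics, which are linear. In $\S~3$ we apply it to a tangent space and study the lines through a general point, following the approach of \cite{IR,R}. This produces $\phi$, but gives only $\dim B\leq23\sqrt e$. The optimal bound, {\bf Proposition \ref{prop:base}}, needs a different subspace. We construct it from the first order deformations of a linear space in a fibre, and show that it carries too few quadrics if $\dim B$ is large.

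The two propositions are proved in $\S~4$ and $\S~5$. In $\S~6$ we return to secant loci and projections.

\begin{remark}
We obtain $C=10^{15}$ and have not tried to optimize it. The theorem does not classify the base $B$, and it gives no structure when $e>n^2/10^4$. Characteristic zero is used throughout.
\end{remark}

\section{Preliminaries}
We work over $\C$. Let $E$ be a finite dimensional vector space and $V=E^*$. We regard elements of $S^2V$ both as quadrics and as symmetric bilinear forms on $E$. For a subspace $I\subset S^2V$, let $Z(I)\subset E$ be its zero set. For $X\subset\P^r$ we take $E=\C^{r+1}$. We write $\widehat X\subset E$ for the affine cone, $\widehat T_wX\subset E$ for its tangent space at $w\neq0$, and $H$ for the hyperplane class.\\

$(2.1)$ A variety $X$ satisfies \textit{property $N_2$} if it is projectively normal, its ideal is generated by quadrics, and their syzygies are generated by linear ones. For $I\subset S^2V$, put
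\begin{equation*}
\Syz(I)=\ker(V\otimes I\to S^3V).
\end{equation*}
Following \cite{V}, we say that $I$ satisfies \textit{condition $K_2$} if the image of $V\otimes\Syz(I)\to S^2V\otimes I$ contains $Q\otimes Q'-Q'\otimes Q$ for all $Q,Q'\in I$. We say that $X$ satisfies $K_2$ if it is cut out by such a space $I$. Clearly $N_2$ implies $K_2$.\\

$(2.2)$ If $I$ satisfies $K_2$, then so does its restriction $I|_\Lambda$ to any subspace $\Lambda\subset E$. Indeed, linear syzygies restrict to linear syzygies, and every Koszul relation of $I|_\Lambda$ is the restriction of one of $I$.\\

$(2.3)$ We recall an argument of \cite{HKS,V}; see also \cite[Corollary 3.2]{P}. Suppose that $I$ satisfies $K_2$, and let $q\in E\setminus Z(I)$. Write $I=\C Q_0\oplus I_q$, where $I_q$ consists of the quadrics vanishing at $q$. Let $U\subset V$ be the space of coefficients of $Q_0$ in linear syzygies, and let $\Lambda_q$ be its zero set. Then $UQ_0\subset(I_q)$, while $K_2$ gives $I_q\subset(U)$. Hence $q\in\Lambda_q$, and $\Lambda_q\cap Z(I)$ is the quadric $Q_0=0$ in $\Lambda_q$. Moreover $\P(\Lambda_q)$ contains every line through $q$ which meets $\P(Z(I))$ in two points, since $I_q$ vanishes on such a line.\\

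$(2.4)$ Let $Y$ be a smooth irreducible nonlinear projective variety of dimension $a$, considered in its span. Its \textit{secant defect} is $\delta=2a+1-\dim\Sec(Y)$. This is the dimension of the secant locus $\Sigma_q(Y)$ of a general point $q\in\Sec(Y)$, that is, of the closure of the set of points of $Y$ spanning secant lines through $q$. If this locus is a quadric hypersurface in a linear space, then $Y$ is called a \textit{QEL manifold}. By Russo's classification \cite[Proposition 1.3 and Corollary 3.1]{R}, a QEL manifold with $\delta>a/2$ and $a>10$ is a quadric.\\

$(2.5)$ Let $X\subset\P^r$ be smooth and let $x\in X$ be general. The lines in $X$ through $x$ form a smooth, possibly empty or disconnected, subvariety $Y_x\subset\P(T_xX)$. Its dimension at a line $\ell$ is $-K_X\cdot\ell-2$. See \cite[Proposition 2.2]{R} and its proof.\\

$(2.6)$ Besides the cone and contraction theorems, we use two facts from Mori theory. Let $X\subset\P^r$ be smooth. First, if a cone in $X$ is made of lines numerically equivalent to $\ell$, then every curve on the cone is numerically proportional to $\ell$ \cite[II.4.21]{K}. Second, if $-K_X\cdot\Gamma\geq l>0$ for all curves $\Gamma$ in an extremal ray, then the nontrivial fibres of its contraction have dimension at least $l-1$ \cite[Theorem 1.1]{W2}.\\

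$(2.7)$ Let $F\subset\P^r$ be a smooth irreducible variety of dimension $f$, covered by lines, with $-K_F=iH$ and $i\geq(f+3)/2$. Then $F$ has Picard number one \cite{W1}, and the lines in $F$ through a general point $x$ span $\P(T_xF)$ \cite[Theorem 2.5]{H}. If $i=f+1$ then $F$ is a linear space, and if $i=f$ then $F$ is a quadric in its span \cite{KO}.

\section{The Main Theorem}
Throughout this section, $X\subset\P^r$ is a nondegenerate smooth irreducible variety of dimension $n$ and codimension $e\geq1$. We assume that it is cut out by a space of quadrics $I$ satisfying $K_2$. We put $C=10^{15}$.

\begin{theorem}\label{thm:main}
Assume that $n\geq100\sqrt e$. Then there is a contraction of an extremal ray $\phi:X\to B$ with the following properties.\\
$(1)$ The general fibre of $\phi$ is a linear space or a smooth quadric in a linear subspace of $\P^r$.\\
$(2)$ $\dim B\leq\min\{23\sqrt e,\ Ce/n\}$.
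\end{theorem}

\begin{corollary}\label{cor:main}
$(1)$ If $X$ has Picard number one and is not a quadric, then $e>n^2/10^4$.\\
$(2)$ If $e\leq Mn$ and $n\geq10^4M$, then $X$ is fibred in linear spaces or quadrics over a variety of dimension at most $CM$.
\end{corollary}

\begin{proof}
If $X$ has Picard number one, then the contraction of an extremal ray maps $X$ to a point. This gives $(1)$. In $(2)$ we have $n^2\geq10^4e$ and $e/n\leq M$.
\end{proof}

Theorem \ref{thm:main} rests on the next two statements.

\begin{proposition}\label{prop:section}
Let $J$ be a space of quadrics on a vector space $\Lambda$ which satisfies $K_2$. Then
\begin{equation*}
\codim(Z(J),\Lambda)\leq23\sqrt{\dim J}.
\end{equation*}
\end{proposition}

\begin{proposition}\label{prop:base}
Let $\phi:X\to B$ be a surjective morphism whose general fibre is a linear space or a smooth quadric of dimension $f\geq20\dim B$. Then $n\cdot\dim B\leq Ce$.
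\end{proposition}

\noindent{\bf Proof of Theorem \ref{thm:main}.} Let $x\in X$ be a general point. We use the same letter for a vector representing it.\\

\textit{Step 1.} We show that $Y_x\subset\P^{n-1}$ has a component of codimension at most $23\sqrt e$. Let $\Lambda$ be a complement to $x$ in $\widehat T_xX$, and put $J=I|_\Lambda$. By $(2.2)$, $J$ satisfies $K_2$. Since $Q(x,\widehat T_xX)=0$ for $Q\in I$, the zero set of $J$ in $\P(\Lambda)$ is $Y_x$.

The map $Q\mapsto Q(x,\cdot)$ takes $I$ to the annihilator of $\widehat T_xX$, which has dimension $e$. For an arc $x(t)$ in $\widehat X$ we have $Q(\dot x,\dot x)+Q(x,\ddot x)=0$. So every quadric in the kernel of this map vanishes on $\widehat T_xX$, and $\dim J\leq e$. By Proposition \ref{prop:section}, $Y_x$ has a component $Y$ of codimension $h\leq23\sqrt e\leq0.23\,n$. Since $n\geq100$,
\begin{equation*}
a:=\dim Y=n-1-h\geq0.76\,n.
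\end{equation*}
By $(2.5)$, $Y$ is smooth and disjoint from the other components of $Y_x$. These therefore have dimension less than $h$.\\

\textit{Step 2.} We show that $Y$ is a linear space or a quadric. Suppose that it is not linear. Its secant defect satisfies $\delta\geq a+1-h$, so $\delta>a/2>h$. Let $q\in\Sec(Y)$ be general. Then $q\notin Y_x$, because $\Sec(Y)$ is irreducible and strictly contains the component $Y$. By $(2.3)$, $\Sigma_q(Y)$ is contained in a quadric hypersurface $\Sigma$ of $\P(\Lambda_q)$, and $\Sigma\subset Y_x$. The components of $\Sigma$ have dimension at least $\delta>h$, so they lie in $Y$. Some line through $q$ meets $\Sigma$ in two distinct points, hence so does the general line through $q$ in $\P(\Lambda_q)$. Thus $\Sigma_q(Y)=\Sigma$ and $Y$ is a QEL manifold. By $(2.4)$ it is a quadric.\\

\textit{Step 3.} Let $\ell$ be a line belonging to $Y$, so that $-K_X\cdot\ell=a+2$. We show that $\ell$ spans an extremal ray, by an argument as in \cite{BSW}. The deformations of $\ell$ form a complete family covering $X$. By semicontinuity, every $y\in X$ is the vertex of a cone $C_y\subset X$ of dimension at least $a+1$ made of lines of this family.

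Since $(K_X+(a+2)H)\cdot\ell=0$, the cone theorem gives an extremal ray on which $K_X+(a+2)H$ is nonpositive. By $(2.6)$, its contraction $\phi:X\to B$ contracts an irreducible variety $G$ of dimension at least $a+1$ to a point. For $y\in G$ we have
\begin{equation*}
\dim(G\cap C_y)\geq2(a+1)-n>0.
\end{equation*}
So $\phi$ contracts a curve on $C_y$, and by $(2.6)$ it contracts $\ell$.\\

\textit{Step 4.} Let $F$ be the fibre of $\phi$ through the general point $x$, and let $f=\dim F$. Then $F$ is smooth and irreducible, $f\geq a+1$, and $-K_F=(a+2)H|_F$. In particular $\dim B\leq h\leq23\sqrt e$. The variety of lines in $F$ through $x$ has pure dimension $a$, so it equals $Y$. By $(2.7)$, $Y$ spans $\P(T_xF)$. By \textit{Step 2} we get $a=f-1$ or $a=f-2$. Applying $(2.7)$ again, we find that $F$ is a linear space or a quadric.\\

\textit{Step 5.} If $n\leq500\sqrt e$, then $n\cdot\dim B\leq500\cdot23\,e\leq Ce$. Otherwise $n\geq21\dim B$, and Proposition \ref{prop:base} applies. \qed\\

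The following examples show that Theorem \ref{thm:main} is sharp up to the constants. For property $N_2$ of the first two, see \cite[$\S~1$ and $\S~4.2$]{P}.

\begin{ex}
The Grassmannian $\G(1,m)$, $m\geq4$, has Picard number one and $e=n(n-2)/8$. So the threshold $n\geq100\sqrt e$ has the right order.
\end{ex}

\begin{ex}
Let $X=\P^b\times\P^f$ be a Segre variety with $1\leq b\leq f$. The smallest dimension of the base of a fibration of $X$ in linear spaces or quadrics is $b$, except for the quadric surface. Since $e=bf$, we have $e/n\leq b\leq2e/n$. The hypothesis of Theorem \ref{thm:main} holds for all $f\geq10^4b$. So the bound $Ce/n$ has the right order in the whole range from $e$ linear in $n$ to $e$ quadratic in $n$.
\end{ex}

\begin{ex}
A smooth complete intersection of two quadrics has $e=2$, and has Picard number one for $n\geq3$. So $N_2$ cannot be replaced by $N_1$. Cones over $\G(1,4)$ show that smoothness cannot be dropped.
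\end{ex}

\section{Quadrics on linear sections}
In this section we prove Proposition \ref{prop:section}. We identify $S^2V$ with the symmetric tensors in $V\otimes V$. Given a Hermitian inner product on $V$, we write $s_{ij}$ for the transposition of two factors of a tensor power and $\Tr_i$ for the partial trace over the $i$-th factor. Partial traces preserve the order on Hermitian operators. The following lemma is proved by the variational method of Kempf and Ness \cite{KN}.

\begin{lemma}\label{lem:metric}
Let $J\subset S^2V$, and suppose that $\dim(J\cap UV)\leq D_0\dim U$ for all subspaces $U\subset V$. Then for every $D>D_0$ there is a Hermitian inner product on $V$ for which the orthogonal projection $P$ of $V\otimes V$ onto $J$ satisfies $\Tr_1P=\Tr_2P\leq D\cdot\mathrm{id}_V$.
\end{lemma}

\begin{proof}
Put $m=\dim V$ and $N=\dim J$, and fix an inner product $g_0$. Let $g\leq g_0$ be another one. Let $\lambda_1\leq\cdots\leq\lambda_m\leq1$ be its eigenvalues relative to $g_0$, with a $g_0$-orthonormal eigenbasis $x_1,\ldots,x_m$. Let $\Delta(g)$ be the determinant of $(g\otimes g)|_J$ relative to $(g_0\otimes g_0)|_J$. By the Cauchy--Binet formula,
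\begin{equation*}
\Delta(g)=\sum_G|p_G|^2\prod_{(i,j)\in G}\lambda_i\lambda_j .
\end{equation*}
Here $G$ runs over the sets of $N$ pairs $i\leq j$, and the $p_G$ are the Pl\"ucker coordinates of a $g_0$-orthonormal basis of $J$ with respect to the normalized monomials $x_ix_j$.

Call $G$ admissible if, for every $k$, at most $D_0k$ of its pairs have $i\leq k$. Order the monomials by decreasing $i$, and take a basis of $J$ in echelon form. A basis element whose pivot has $i\leq k$ lies in $\langle x_1,\ldots,x_k\rangle V$. So the set $G$ of pivots is admissible, and $p_G\neq0$. Since the orthonormal bases of $V$ form a compact set, the sum of $|p_G|^2$ over the admissible $G$ is at least some $c>0$ independent of $g$. For admissible $G$, summation by parts gives
\begin{equation*}
\prod_{(i,j)\in G}\lambda_i\lambda_j\geq\prod_{(i,j)\in G}\lambda_i^2\geq(\lambda_1\cdots\lambda_m)^{2D_0}.
\end{equation*}
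Therefore
\begin{equation*}
\Phi(g):=2D\log\det g-\log\Delta(g)\leq2(D-D_0)\log\det g-\log c,
\end{equation*}
and $\Phi$ attains a maximum on $\{0<g\leq g_0\}$. Use a maximizer $g$ as the inner product. Let $\pi$ be an orthogonal projection of rank one. The derivative of $\Phi$ along $g((1-t\pi)\,\cdot,\cdot)$ at $t=0^+$ is
\begin{equation*}
-2D+\Tr\big(P(\pi\otimes1+1\otimes\pi)\big)=-2D+2\Tr(\pi\Tr_2P).
\end{equation*}
This is nonpositive for every $\pi$, which proves the lemma.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:section}.} Restrict $J$ to a general subspace whose dimension is the codimension of $Z(J)$. By $(2.2)$ we may thus assume that $Z(J)=0$ and $\Lambda\neq0$, and we must show that $\dim J\geq(\dim\Lambda)^2/529$. Restricting once more, we may assume that $\Lambda$ minimizes $\dim(J|_{\Lambda'})/(\dim\Lambda')^2$ among its nonzero subspaces $\Lambda'$.

Put $V=\Lambda^*$, $m=\dim V$ and $N=\dim J$. Then $N\geq m$. For a subspace $U\subset V$ of dimension $k$, minimality gives
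\begin{equation*}
\dim(J\cap UV)\leq N-\frac{N(m-k)^2}{m^2}\leq\frac{2N}{m}\,k.
\end{equation*}
Fix $D>2N/m$ and choose an inner product as in Lemma \ref{lem:metric}. Let $P_{ij}$ denote $P$ acting on the factors $i$ and $j$.

Number the factors of $V^{\otimes3}$ by $2,3,4$, and let $\Pi_{234}$ be the orthogonal projection onto $\Syz(J)\subset V\otimes J$. A linear syzygy $z$ satisfies $z+s_{23}z+s_{24}z=0$. Since $s_{24}=s_{34}s_{23}s_{34}$, applying $P_{34}$ shows that $z$ is an eigenvector of the Hermitian operator $P_{34}s_{23}P_{34}$ with eigenvalue $-1/2$. Hence
\begin{equation*}
\Pi_{234}\leq4(P_{34}s_{23}P_{34})^2=4P_{34}P_{24}P_{34}.
\end{equation*}
So $\Theta:=\Tr_2\Pi_{234}$ satisfies $0\leq\Theta\leq4DP_{34}$. It follows that
\begin{equation}\label{eq:traces}
\dim\Syz(J)=\Tr\Theta\leq4DN\quad\mbox{and}\quad\Tr\Theta^2\leq16D^2N.
\end{equation}

Now work in $V^{\otimes4}$, where $\Pi=\Pi_{234}$ is the projection onto $V\otimes\Syz(J)$. For the Hilbert--Schmidt norm, \eqref{eq:traces} gives
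\begin{align*}
\|\Pi s_{12}\Pi\|^2&=\Tr(\Pi_{234}\Pi_{134})=\Tr\Theta^2\leq16D^2N,\\
\|\Pi P_{12}\Pi\|^2&\leq\Tr(P_{12}\Pi_{234})\leq D\dim\Syz(J)\leq4D^2N.
\end{align*}
Thus $T=\Pi(2P_{12}-s_{12})\Pi$ has $\|T\|^2\leq64D^2N$.

By $K_2$, the elements $z\in V\otimes\Syz(J)$ with $z+s_{12}z\in J\otimes J$ form a space of dimension at least $\binom N2$. For such $z$ we have $2P_{12}z=P_{12}(z+s_{12}z)=z+s_{12}z$, that is, $Tz=z$. Therefore $\binom N2\leq64D^2N$. Letting $D$ tend to $2N/m$, we obtain
\begin{equation*}
(N-1)\,m^2\leq512N^2 .
\end{equation*}
If $N>529$, this gives $m^2\leq529N$. If $N\leq529$, the same inequality follows from $m\leq N$. \qed

\section{The dimension of the base}
This section is devoted to Proposition \ref{prop:base}. For a bilinear map $\xi:A\times L\to E$ and subspaces $A_1\subset A$, $L_1\subset L$, we write $\xi(A_1,L_1)$ for the span of the values of $\xi$ on $A_1\times L_1$. We begin with a lemma of linear algebra. It says that if all pairs of subspaces of small codimension span most of $\xi(A,L)$, then so do certain much smaller pairs.

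\begin{lemma}\label{lem:spanning}
Let $v=\dim\xi(A,L)$ and $0<\varepsilon<1$. Let $0<\alpha,\omega\leq v$ be real numbers with $\alpha\omega\geq8v$. Assume that
\begin{equation}\label{eq:stable}
\dim\xi(A_1,L_1)\geq(1-\varepsilon)v\quad\mbox{whenever $\codim A_1\leq\alpha$ and $\codim L_1\leq\omega$}.
\end{equation}
Then there are subspaces $S,W\subset L$ and $A''\subset A$ with
\begin{equation*}
\dim S\leq2v/\alpha,\qquad\dim W\leq\omega,\qquad\dim A''\leq5v/\omega,
\end{equation*}
such that both $\xi(A,S)$ and $\xi(A'',W)$ have dimension at least $(1-\varepsilon)v$.
\end{lemma}

\begin{proof}
We use the following form of a standard fact on spaces of matrices of bounded rank (cf. \cite{F}).
\begin{enumerate}
\item[$(*)$] Let $E'\subset E$ be a subspace, let $w$ be a general point of an irreducible variety $Z\subset L$, and let $A_1=\{a\in A\mid\xi(a,w)\in E'\}$. Then $\xi(A_1,T_wZ)\subset E'+\xi(A,w)$.
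\end{enumerate}
Indeed, the rank of $\xi(\cdot,w)$ modulo $E'$ is constant on $Z$ near $w$. So along an arc $w(t)$ in $Z$, any $a\in A_1$ extends to an arc $a(t)$ with $\xi(a(t),w(t))\in E'$. Differentiating gives $(*)$.

Let $Z_{E'}\subset L$ be the closed set of those $w$ for which $\dim(E'+\xi(A,w))$ is at most $\dim E'+\alpha$ and is less than $(1-\varepsilon)v$. By $(*)$ and \eqref{eq:stable}, every component of $Z_{E'}$ has codimension greater than $\omega$.

For a sequence $w_1,w_2,\ldots$ in $L$, put $E_k=\sum_{i\leq k}\xi(A,w_i)$. Choose $w_k\notin Z_{E_{k-1}}$ successively, and stop as soon as $\dim E_k\geq(1-\varepsilon)v$. Every step but the last raises the dimension by more than $\alpha$. So $k\leq v/\alpha+1\leq2v/\alpha$, and we let $S$ be the span of $w_1,\ldots,w_k$.

Next put $m=\lfloor\omega/2\rfloor$. Since $\omega\geq8$, we have $m\geq\omega/4\geq2v/\alpha$. Call $(w_1,\ldots,w_m)\in L^m$ bad if $\dim E_m<(1-\varepsilon)v$. In a bad sequence at most $v/\alpha\leq m/2$ steps raise the dimension by more than $\alpha$. Hence $w_k\in Z_{E_{k-1}}$ for at least $m/2$ indices $k$. It follows that the bad sequences have codimension greater than $\omega m/2\geq m^2$ in $L^m$. Badness depends only on the span of the sequence, and the $m$-dimensional subspaces of $\C^{2m}$ form a variety of dimension $m^2$. Therefore a general linear map $\psi:\C^{2m}\to L$ satisfies
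\begin{equation}\label{eq:all}
\dim\xi(A,\psi(W_1))\geq(1-\varepsilon)v\quad\mbox{for all $W_1\subset\C^{2m}$ with $\dim W_1\geq m$}.
\end{equation}
Let $W$ be the image of $\psi$.

Finally, choose general elements $a_1,a_2,\ldots$ of $A$ successively. Stop at the first $k$ for which adding $\xi(a_k,W)$ to $E'=\sum_{i<k}\xi(a_i,W)$ raises the dimension by at most $m$. Then $k\leq v/m+1\leq5v/\omega$. Let $A''$ be the span of $a_1,\ldots,a_k$. The space
\begin{equation*}
W_1=\{u\in\C^{2m}\mid\xi(a_k,\psi(u))\in E'\}
\end{equation*}
has dimension at least $m$. By $(*)$, with the roles of the two factors exchanged, $\xi(A,\psi(W_1))\subset\xi(A'',W)$. We conclude by \eqref{eq:all}.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:base}.} Put $b=\dim B$ and $R=r+1$. We may assume that $b\geq1$. Let $F$ be a general fibre, and let $E_F\subset E$ be the linear span of $\widehat F$. Let $L\subset\widehat F$ be a linear subspace of maximal dimension $\lambda$. Then $\lambda\geq(f+1)/2$, so
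\begin{equation}\label{eq:lambda}
b\leq\lambda/10\quad\mbox{and}\quad n+1\leq2.1\,\lambda .
\end{equation}
Two general fibres are disjoint, so $r\geq2f+1$. As $f\geq20n/21$, this gives $R\leq2.2\,e$. It therefore suffices to prove that $b<6\cdot10^{13}R/\lambda$. Suppose, to the contrary, that
\begin{equation}\label{eq:contrary}
b\geq6\cdot10^{13}R/\lambda .
\end{equation}
We will construct a subspace $\Lambda\subset E$ for which $I|_\Lambda$ violates Proposition \ref{prop:section}.\\

\textit{Step 1. Moving the fibre.} Choose analytic coordinates $t\in A=\C^b$ on $B$ centred at $\phi(F)$. For small $t$ there are injective linear maps $\gamma(t):E_F\to E$, holomorphic in $t$, such that $\gamma(0)$ is the inclusion and $\gamma(t)$ takes $F$ to $\phi^{-1}(t)$. For linear fibres, this is a local frame of a vector bundle. If $F$ is a quadric, then its span is not contained in $X$, since otherwise $\phi$ would contract the span. So some $Q_0\in I$ cuts out each nearby fibre in its span, and we take a local frame which is orthonormal for $Q_0$.

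Define a bilinear map $\xi:A\times L\to E$ by $\xi(a,w)=(\partial_a\gamma)(0)\,w$. For $w\neq0$, the vector $\xi(a,w)$ lies in $\widehat T_wX$, and the differential of $\phi$ takes it to $a$. Moreover $E_F\cap\widehat T_wX=\widehat T_wF$; for a quadric this holds because $Q_0(w,\widehat T_wX)=0$. Hence
\begin{equation}\label{eq:nondeg}
\xi(a,w)\notin E_F\quad\mbox{and}\quad\widehat T_wX\subset E_F+\xi(A,w)\qquad\mbox{for $a\neq0$, $w\neq0$}.
\end{equation}
For $Q\in I$ and $w,w'\in L$ we have $Q(\gamma(t)w,\gamma(t)w')=0$. Differentiating once gives
\begin{equation}\label{eq:first}
Q(\xi(a,w),w')+Q(w,\xi(a,w'))=0.
\end{equation}
If $Q(w,\cdot)=Q(w',\cdot)=0$, then differentiating twice gives
\begin{equation}\label{eq:second}
Q(\xi(a,w),\xi(a',w'))+Q(\xi(a',w),\xi(a,w'))=0.
\end{equation}

\textit{Step 2. Shrinking $A$ and $L$.} Put $\varepsilon=0.03$, and for $v>0$ define
\begin{equation*}
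\alpha(v)=4\cdot10^{11}\left(\frac Rv+\frac{\sqrt{Rv}}{\lambda}\right),\qquad
\omega(v)=\frac{2\cdot10^6\,v}{\alpha(v)} .
\end{equation*}
Then
\begin{equation}\label{eq:omega}
\omega(v)\leq5\cdot10^{-6}\min\left\{v^2/R,\ \lambda\sqrt{v/R}\right\}.
\end{equation}
Start with $(A_0,L_0)=(A,L)$, and write $v_k=\dim\xi(A_k,L_k)$. As long as it is possible, choose $A_{k+1}\subset A_k$ of codimension at most $\alpha(v_k)$ and $L_{k+1}\subset L_k$ of codimension at most $\omega(v_k)$ such that $v_{k+1}<(1-\varepsilon)v_k$.

We claim that $A_k\neq0$ and $\dim L_k\geq\lambda/2$ at every stage. By \eqref{eq:nondeg}, these two properties imply $v_k\geq\lambda/2$. Suppose that they hold up to $k$. Since $v_0\leq R$, summing geometric series gives
\begin{equation*}
\sum_{i\leq k}\sqrt{v_i/R}\leq\frac2\varepsilon<67\quad\mbox{and}\quad
\sum_{i\leq k}\frac R{v_i}\leq\frac{2R}{\varepsilon\lambda}<\frac{67R}{\lambda}.
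\end{equation*}
By \eqref{eq:contrary} and \eqref{eq:omega}, we get
\begin{equation}\label{eq:sums}
\sum_{i\leq k}\alpha(v_i)<b\quad\mbox{and}\quad\sum_{i\leq k}\omega(v_i)<\lambda/2 .
\end{equation}
This proves the claim for $k+1$.

The process stops at some pair $(A',L')$. Put $E'=\xi(A',L')$, $v=\dim E'$, $\alpha=\alpha(v)$ and $\omega=\omega(v)$. Then \eqref{eq:stable} holds for $\xi$ on $A'\times L'$. We have $\alpha<b\leq v$ by \eqref{eq:sums} and \eqref{eq:lambda}, and $\omega\leq v$ by \eqref{eq:omega}. Also $\alpha\omega=2\cdot10^6v$. So Lemma \ref{lem:spanning} provides subspaces $S,W\subset L'$ and $A''\subset A'$. Define
\begin{equation*}
E''=\xi(A',S)\cap\xi(A'',W)\quad\mbox{and}\quad\Lambda=L+E''.
\end{equation*}
Note that $E''$ has codimension at most $2\varepsilon v$ in $E'$.\\

\textit{Step 3. There are few quadrics on $\Lambda$.} Let $I'\subset I$ consist of the quadrics $Q$ with
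\begin{equation*}
Q(S+W,E)=0\quad\mbox{and}\quad Q(\xi(A'',S),E')=0.
\end{equation*}
Since $\dim S\leq2v/\alpha\leq\omega$, the number of linear conditions imposed is at most
\begin{equation*}
2\omega R+\frac{5v}{\omega}\cdot\frac{2v}{\alpha}\cdot v\ \leq\ 10^{-5}v^2+5\cdot10^{-6}v^2 ,
\end{equation*}
where we used \eqref{eq:omega}.

Let $Q\in I'$. Apply \eqref{eq:second} with $a\in A'$, $a'\in A''$, $w\in S$ and $w'\in W$. The second term vanishes by the definition of $I'$. So $\xi(A',S)$ and $\xi(A'',W)$ are orthogonal for $Q$, and hence $Q(E'',E'')=0$. By \eqref{eq:first}, $Q(\xi(A',S),L)=0$, and hence $Q(E'',L)=0$. Finally $Q(L,L)=0$. Thus $I'$ vanishes on $\Lambda$, and
\begin{equation}\label{eq:few}
\dim I|_\Lambda\leq1.5\cdot10^{-5}v^2 .
\end{equation}

\textit{Step 4. The section by $\Lambda$ has large codimension.} Let $Z$ be a component of $\widehat X\cap\Lambda$ of maximal dimension, and let $h$ be its codimension in $\Lambda$. Since $\dim Z\leq n+1$, \eqref{eq:lambda} gives
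\begin{equation}\label{eq:h1}
h+2\varepsilon v\geq v-2.1\,\lambda .
\end{equation}
We claim that also
\begin{equation}\label{eq:h2}
h+2\varepsilon v\geq0.4\,\lambda .
\end{equation}
This is clear if $h\geq\lambda$. Otherwise the cone $Z$ contains a nonzero vector $w\in L$. By \eqref{eq:nondeg},
\begin{equation*}
\dim Z\leq\dim(\widehat T_wX\cap\Lambda)\leq\dim(E_F\cap\Lambda)+b.
\end{equation*}
So $h+b$ is at least the dimension of the image of $\Lambda$ in $E/E_F$. By \eqref{eq:nondeg} again, the image of $E'$ in $E/E_F$ has dimension at least $\dim L'\geq\lambda/2$. Hence $h+b\geq\lambda/2-2\varepsilon v$, and \eqref{eq:h2} follows from \eqref{eq:lambda}.

Together, \eqref{eq:h1} and \eqref{eq:h2} give $v\leq6.25\,(h+2\varepsilon v)$, that is, $h\geq v/10$. By $(2.2)$ and Proposition \ref{prop:section},
\begin{equation*}
\dim I|_\Lambda\geq\frac{v^2}{52900}>1.8\cdot10^{-5}v^2 .
\end{equation*}
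This contradicts \eqref{eq:few}. \qed

\section{Secant loci and simple projections}
Let $X\subset\P^r$ be a nondegenerate smooth irreducible variety of codimension $e\geq2$ satisfying property $N_2$. For $q\notin X$, let $X_q\subset\P^{r-1}$ be its projection from $q$. By \cite[Corollary 3.2 and Theorem 3.3]{P}, the secant locus $\Sigma_q(X)$ is empty or a quadric hypersurface in a linear space through $q$, and
\begin{equation*}
\depth(X_q)=\min\{\depth(X),\ \dim\Sigma_q(X)+2\}.
\end{equation*}
Theorem \ref{thm:main} locates the centres $q$ for which these numbers can be large.

\begin{corollary}\label{cor:secant}
Assume that $n\geq100\sqrt e$, and let $\phi:X\to B$ be as in Theorem \ref{thm:main}. If $q$ does not lie in the linear span of any scheme-theoretic fibre of $\phi$, then
\begin{equation*}
\dim\Sigma_q(X)\leq\max\{2,\dim B\}\quad\mbox{and}\quad\depth(X_q)\leq Ce/n+4 .
\end{equation*}
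\end{corollary}

\begin{proof}
Suppose that $\Sigma=\Sigma_q(X)$ has dimension greater than $\max\{2,\dim B\}$. By the Grothendieck--Lefschetz theorem, its Picard group is generated by $H$. Since $\phi|_\Sigma$ is not finite, a very ample line bundle on $B$ pulls back to the trivial bundle on $\Sigma$. As $H^0(\Sigma,\mathcal O_\Sigma)=\C$, the scheme $\Sigma$ lies in a fibre of $\phi$. Its span contains $q$, which is a contradiction. The bound on the depth now follows from the formula above and Theorem \ref{thm:main}.(2).
\end{proof}

\end{document}
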